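\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{indentfirst}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\les}{\lesssim}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\large\bf Uniform well-posedness and inviscid limit for the Landau-Lifshitz-Gilbert equation in the critical Sobolev space}
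\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}
\footnotesize {\bf Abstract.} We consider the Landau-Lifshitz-Gilbert equation $\partial_tu=u\times\Delta u-\e\,u\times(u\times\Delta u)$ for maps from $\R^d$, $d\geq2$, to the sphere. We prove that it is well-posed in the critical Sobolev space $H^{d/2}$ uniformly in the damping $\e$, globally for small data and locally for arbitrary data, and that its solutions $u^\e$ converge in this space to a Schr\"odinger map $u^0$ as $\e\to0$. For $d=2$ this is the inviscid limit in the energy space. For small data we also describe the limit on the whole half-line: $u^\e(t)-e^{\e t\Delta}u^0(t)\to0$ in $H^{d/2}$, uniformly in $t\geq0$.
\end{minipage}
\end{center}

\section{Introduction}

This paper is concerned with the Cauchy problem for the Landau-Lifshitz-Gilbert (LLG) equation in dimensions $d\geq2$,
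\begin{equation}\label{LLG}
\begin{cases}
\partial_tu=u\times\Delta u+\e\,\tau(u),\quad (x,t)\in\R^d\times\R^+,\\
u(x,0)=\phi(x).
\end{cases}
\end{equation}
Here $u$ takes values in the unit sphere $\Sp\subset\R^3$, $0<\e\leq1$ is the Gilbert damping, and
\[
\tau(u)=\Delta u+|\nabla u|^2u=-u\times(u\times\Delta u).
\]

Setting $\e=0$ gives the Schr\"odinger map equation
\begin{equation}\label{SM}
\partial_tu=u\times\Delta u,\quad u(x,0)=\phi(x).
\end{equation}
Both models describe the magnetization of a ferromagnet \cite{Gi,LL}, and in many materials the damping is small. Both are invariant under $u\mapsto u(\la x,\la^2t)$. The critical Sobolev index is therefore $d/2$, which for $d=2$ is that of the energy.

Each of the two equations has a well developed theory. Smooth local solutions of \eqref{SM} were constructed in \cite{DW,Mc,SSB}. Ionescu and Kenig \cite{IK} and Bejenaru \cite{Be} proved global well-posedness for small data in the Besov space $\dot B^{d/2}_{2,1}$, $d\geq3$, and Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} reached the critical Sobolev space for all $d\geq2$. For conditional results on large data, see \cite{DS,Sm}. For \eqref{LLG} with fixed $\e$, weak solutions are found in \cite{AS,GHo}, small data results in critical spaces in \cite{GL,LLW,Me}, and recent continuation criteria in \cite{CH}. These critical results for \eqref{LLG} rest on parabolic smoothing, and their constants degenerate as $\e\to0$.

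For very regular data the inviscid limit follows, for short times, from the energy method \cite{DW}. The best result at critical regularity that we know of is due to Guo and Huang \cite{GH}. For $d\geq3$ and small data in $\dot B^{d/2}_{2,1}$, they proved uniform global well-posedness and convergence on bounded time intervals. Their proof uses the stereographic projection, which requires $\dot B^{d/2}_{2,1}\subset L^\infty$ and smallness, and it uses a maximal function estimate which is false for $d=2$. The critical Sobolev space, the dimension two, large critical data and unbounded time intervals all appear to have remained open. We treat the four together.

Our starting point is the idea by which Chen, Guo and Han \cite{CGH} handled the Benjamin-Ono-Burgers equation; see also \cite{GW}. They solve the damped problem in local smoothing spaces of the undamped one. The decisive step \cite[Lemma 3.2]{CGH} is that the quotient of the undamped symbol by the damped symbol is a multiplier on these spaces, uniformly in $\e$. In other words, the damped operator controls the undamped one. Lemma \ref{key} below is a physical space form of this principle, for Schr\"odinger operators with a magnetic potential.

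Three further ingredients are needed. First, the $L^1_xL^2_t$ norm used in \cite{CGH} is replaced by the $L^1_{t,x}$ norm of the product of a function and its forcing term. This is the quantity required by the bilinear virial identity of Planchon and Vega \cite{PV}, so no maximal function estimate is needed. Such identities were applied to \eqref{SM} by Smith \cite{Sm} and Dodson \cite{Do}; see also \cite{IT}. Second, we work in a moving frame, as in \cite{CSU,BIKT}. Our frame is parallel along a linear mollification of the map, a variant of Tao's microlocal and caloric gauges \cite{T1,T2}. Third, for large data the low frequency part of the connection is large, and we keep it inside the linear operator.

Fix $Q\in\Sp$. Let
\[
H^\sigma_Q=\{\phi:\R^d\to\Sp:\ \phi-Q\in H^\sigma\},\qquad H^\infty_Q=\bigcap_\sigma H^\sigma_Q,
\]
with the induced metrics. A \emph{smooth solution} is one in $C([0,T];H^\infty_Q)$. As in \cite{BIKT}, a \emph{solution} of \eqref{LLG} on $[0,T]$, $\e\in[0,1]$, means a limit in $C([0,T];H^{d/2}_Q)$ of smooth solutions with the same $\e$. It satisfies the equation in distributions, since $u\times\Delta u=\dv(u\times\nabla u)$.

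\begin{thm}\label{main}
Let $d\geq2$ and $\sigma\geq d/2$.

(a) For $\e\in[0,1]$ and $\phi\in H^{d/2}_Q$, the problem \eqref{LLG} has a unique solution $S_\e(\phi)$ on a maximal interval $[0,T_\e(\phi))$. It is continuous with values in $H^\sigma_Q$ if $\phi\in H^\sigma_Q$. The times $T_\e(\phi)$ have a positive lower bound as $\e$ ranges over $[0,1]$ and $\phi$ over a compact subset of $H^{d/2}_Q$.

(b) There are $\delta,C>0$, depending only on $d$ and $\sigma$, with the following property. If $\phi,\phi'\in H^\sigma_Q$ have $\dot H^{d/2}$ norm at most $\delta$, then $T_\e(\phi)=\infty$ for all $\e\in[0,1]$, and for all $t\geq0$ and $\e,\e'\in[0,1]$,
\begin{align*}
\|S_\e(\phi)(t)\|_{\dot H^s}&\leq C\|\phi\|_{\dot H^s},\qquad 1\leq s\leq\sigma,\\
\|S_\e(\phi)(t)-S_{\e'}(\phi')(t)\|_{L^2}&\leq C\|\phi-\phi'\|_{L^2}+C\sqrt t\,|\sqrt\e-\sqrt{\e'}|\,\|\nabla\phi\|_{L^2}.
\end{align*}

(c) Let $\phi\in H^\sigma_Q$ be of arbitrary size and $T<T_0(\phi)$. Then $T<T_\e(\phi)$ for small $\e$, and
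\[
\lim_{\e\to0}\|S_\e(\phi)-S_0(\phi)\|_{C([0,T];H^\sigma)}=0,\qquad \|S_\e(\phi)-S_0(\phi)\|_{C([0,T];L^2)}=O(\sqrt\e).
\]
More generally, if $(\e_n,\phi_n)\to(\e,\phi)$ in $[0,1]\times H^\sigma_Q$ and $T<T_\e(\phi)$, then $T<T_{\e_n}(\phi_n)$ for large $n$ and $S_{\e_n}(\phi_n)\to S_\e(\phi)$ in $C([0,T];H^\sigma_Q)$.

(d) For $\phi$ as in (b),
\[
\lim_{\e\to0}\ \sup_{t\geq0}\ \|S_\e(\phi)(t)-e^{\e t\Delta}S_0(\phi)(t)\|_{H^\sigma}=0.
\]
\end{thm}

The factor $e^{\e t\Delta}$ in (d) cannot be dropped unless $\phi\equiv Q$. Indeed, $\|\nabla S_0(\phi)(t)\|_{L^2}$ is constant, whereas $\|\nabla e^{\e t\Delta}S_0(\phi)(t)\|_{L^2}=O((\e t)^{-1/2})$. Unlike \cite{GH}, we assume $\phi-Q\in L^2$, but this norm need not be small. No low regularity theory for \eqref{SM} is used: $S_0(\phi)$ is obtained as the limit of the damped solutions. For small data it is the solution of \cite{BIKT}.

\medskip
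{\bf Notations.} We fix an even integer $m\geq\max(\sigma,2d+20)$. Constants in $\les$ depend only on $d$ and $m$ unless a subscript indicates otherwise; they never depend on $\e$. We write $\|\cdot\|_p$ for the $L^p_x$ norm and $L^qL^p$ for $L^q([0,T];L^p_x)$. Repeated spatial indices are summed. We set
\[
z=\e+i,\quad \rho=\tfrac d2-1,\quad r=\tfrac{2d}{d-1},\qquad\text{so that}\qquad \tfrac12=\tfrac1r+\tfrac1{2d},\quad \tfrac1{r'}=\tfrac1r+\tfrac1d=\tfrac12+\tfrac1{2d}.
\]

\section{Function spaces and known results}

Let $\chi$ be smooth, real and radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Put $J_\la=\chi(D/\la)$, $\dot J_\la=\la\partial_\la J_\la$, $P_{\leq k}=J_{2^k}$ and $P_k=P_{\leq k}-P_{\leq k-1}$. We treat two regimes at once, distinguished by a lowest frequency $\Lambda\in\{0,1\}$.
\begin{itemize}
\item If $\Lambda=0$ (small data), dyadic indices run over $\mathbb Z$ and $T<\infty$ is arbitrary.
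\item If $\Lambda=1$ (large data), dyadic indices are nonnegative and $T\leq1$. We set $P_{\leq k}=0$ for $k<0$, so that $P_0=J_1$.
\end{itemize}
Let $\tP_k=\sum_{|l-k|\leq2}P_l$. Let $\|f\|_{d,\la}=\sup_x\|f\|_{L^d(B(x,1/\la))}$, with $\|f\|_{d,0}=\|f\|_d$.

\begin{defn}
A weight is a positive sequence $\om$ with $1\leq\om_{k+1}/\om_k\leq2^m$. We put $\om^+_k=2^k\om_k$ and
\[
\|f\|_{\B^\om_p}^2=\sum_k\om_k^2\|P_kf\|_p^2 .
\]
When $\om_k=2^{sk}$ we write $s$ in place of $\om$.
\end{defn}

All estimates will be uniform over weights. By the Littlewood-Paley and Bernstein inequalities \cite{BCD},
\begin{equation}\label{emb}
\B^0_p\subset L^p\ \ (2\leq p<\infty),\qquad L^p\subset\B^0_p\ \ (1<p\leq2),\qquad \B^\rho_2\subset\B^0_d,\qquad \B^\rho_r\subset\B^0_{2d}.
\end{equation}
Let $1\leq s\leq m$. For every compact subset of $H^s$ there is a weight with $\om_k=2^{(s-1)k}\theta_k$ for $k\geq0$, $1\leq\theta_k\nearrow\infty$, and $\om_k=\om_0$ for $k<0$, such that $\|\nabla f\|_{\B^\om_2}$ is bounded on that set. For such a weight,
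\begin{equation}\label{cpt}
\|f\|_{H^s}\les2^{ns}\|f\|_2+\theta_n^{-1}\|\nabla f\|_{\B^\om_2},\qquad n\geq0.
\end{equation}
Thus $L^2$ convergence and a bound in this weighted norm imply $H^s$ convergence.

A \emph{potential} is a family $A=(A_1,\dots,A_d)$ of anti-Hermitian $3\times3$ matrix functions with $A,\nabla A\in L^\infty_{t,x}$. We write
\begin{gather*}
L^A_\e=\partial_t-(\e+i)(\Delta+2A\cdot\nabla),\qquad \beta(A)=\int_0^T\big(\|A\|_\infty^2+\|\nabla A\|_\infty\big)\,dt,\\
\pair wf=\sup_{y\in\R^d}\int_0^T\!\!\int|w(x+y,t)|\,|f(x,t)|\,dx\,dt.
\end{gather*}
Let $\cD_k$ be the set of $w\in C^1([0,T];L^2(\R^d;\mathbb C^3))$ whose spatial spectrum lies in the support of the symbol of $\tP_k$.

\begin{defn}
Let $\eta\in(0,1]$ be a parameter. For $w\in\cD_k$ put
\[
[w]_k^2=\|w\|_{L^\infty L^2}^2+\eta^2\|w\|_{L^4L^r}^2+\inf_{\beta(A)\leq1}\pair w{L^A_0w},
\]
and let $\|\Phi\|_{X^\om}^2=\sum_k\om_k^2[P_k\Phi]_k^2$. With suprema over $w\in\cD_k$, $[w]_k\leq1$, define
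\[
\|f\|_{N_k}=\sup_w\iint|f||w|,\qquad \|f\|_M=\sup_k\sup_w\,2^k\!\iint|f||w|^2,\qquad \|f\|_Y=\big\||f|^2\big\|_M^{1/2}.
\]
\end{defn}

None of these quantities involves $\e$, and all dependence of constants on $\eta$ will be displayed. The quantity $[\,\cdot\,]_k$ is homogeneous and translation invariant; we never use a triangle inequality for it. On the other hand $N_k$, $M$ and $Y$ are translation invariant seminorms which increase with $|f|$. Hence convolution with $K\in L^1_x$ has norm at most $\|K\|_1$ on each of them. For $w\in\cD_k$ we have $\nabla w=K*w$ with $\|K\|_1\les2^k$. H\"older's inequality therefore gives
\begin{equation}\label{basic}
\begin{gathered}
\|f\|_{N_k}\leq\min\big(\|f\|_{L^1L^2},\ \eta^{-1}\|f\|_{L^{4/3}L^{r'}}\big),\qquad \pair wf\leq[w]_k\|f\|_{N_k},\\
\|fg\|_M\leq\|f\|_Y\|g\|_Y,\qquad \|A\cdot\nabla w\|_{N_k}\les\|A\|_M[w]_k.
\end{gathered}
\end{equation}
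By Minkowski's inequality, $\|\Phi\|_{X^\om}$ dominates $\|\Phi\|_{L^\infty\B^\om_2}$ and $\eta\|\Phi\|_{L^4\B^\om_r}$.

\begin{rem}\label{cont}
If $\Phi\in C^1_tH^\infty$, then $\|\Phi\|_{X^\om}$ is finite, as one sees by taking $A=0$. It is nondecreasing and continuous in $T$, and tends to $\|\Phi(0)\|_{\B^\om_2}$ as $T\to0$. Indeed, extending $A$ by zero shows that the infimum in $[w]_k^2$ grows by at most $\int_T^{T'}\|w\|_2\|L^0_0w\|_2\,dt$ when $T$ is increased to $T'$.
\end{rem}

The next two lemmas are weighted forms of standard facts of paradifferential calculus \cite{BCD}. Fix a smooth map $\Pi:\R^3\to\R^3$ with $\Pi(y)=y/|y|$ for $|y|\geq1/4$.

\begin{lem}\label{sum}
(a) Let $f=\sum_jf_j$ with $\|\nabla^nf_j\|_p\les2^{nj}c_j$ for $0\leq n\leq m+2$. Then
\[
\|f\|_{\B^{\om^+}_p}\les\|2^j\om_jc_j\|_{\ell^2},\qquad\text{and}\qquad \|f\|_{\B^\om_p}\les\|\om_jc_j\|_{\ell^1}\ \text{ if }1<p\leq2.
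\]

(b) Let $\|\nabla^nG_\la\|_\infty\les\la^n$ for $n\leq m+2$, and $f\in Q+H^\infty$. Then
\[
\Big\|\nabla\int_\Lambda^\infty G_\la\,\dot J_\la f\,\frac{d\la}\la\Big\|_{\B^\om_p}+\Lambda\|G_1P_0\nabla f\|_{\B^\om_p}\les\|\nabla f\|_{\B^\om_p}.
\]
In particular, $\|\nabla\Pi(f)\|_{\B^\om_p}\les\|\nabla f\|_{\B^\om_p}$ if $\|f\|_\infty\les1$.
\end{lem}
{\bf Proof.} Using $n=0$ for $k\leq j$ and $n=m+2$ for $k>j$, we get $2^k\om_k\|P_kf_j\|_p\les2^{-|k-j|}2^j\om_jc_j$. This gives the first bound in (a). If $p\leq2$, we use $\om_k\leq\om_j$ and $L^p\subset\B^0_p$ for $k\leq j$ instead, and find $\|f_j\|_{\B^\om_p}\les\om_jc_j$.

For (b), split the integral dyadically and apply (a), noting that
\begin{equation}\label{cj}
\|\dot J_\la f\|_p\les2^{-l}\sum_{j=l}^{l+2}\|P_j\nabla f\|_p,\qquad 2^l\leq\la\leq2^{l+1}.
\end{equation}
The term $G_1P_0\nabla f$ is a single piece $f_0$. Finally, $\Pi(f)=\Pi(J_\Lambda f)+\int_\Lambda^\infty\Pi'(J_\la f)\dot J_\la f\,d\la/\la$, where $J_0f=Q$. $\hfill\Box$

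\begin{lem}\label{prod}
(a) If $1<p\leq2\leq p_i,q_i<\infty$ and $1/p=1/p_i+1/q_i$ for $i=1,2$, then
\[
\|fg\|_{\B^\om_p}\les\|f\|_{\B^\om_{p_1}}\|g\|_{\B^0_{q_1}}+\|f\|_{\B^0_{q_2}}\|g\|_{\B^\om_{p_2}}.
\]
(b) If $2\leq p<\infty$, then
\[
\|fg\|_{\B^\om_p}\les(\|g\|_\infty+\|\nabla g\|_d)\|f\|_{\B^\om_p}+\|f\|_{d,\Lambda}\|\nabla g\|_{\B^\om_p}.
\]
\end{lem}
{\bf Proof.} (a) Write $fg=\sum_j(P_jf\,P_{\leq j-3}g+P_{\leq j-3}f\,P_jg+P_jf\,\tP_jg)$. The first two terms have frequency $\sim2^j$ and are bounded by H\"older's inequality and \eqref{emb}. For the third use the $\ell^1$ bound of Lemma \ref{sum}(a) and the Cauchy-Schwarz inequality.

(b) We have
\[
P_k(fg)=P_k(P_{\leq k-4}f\,\tP_kg)+\sum_{|j-k|\leq3}P_k(P_jf\,g)+\sum_{j\geq k+4}P_k(P_jf\,\tP_jg).
\]
In the first term use $\|P_{\leq k-4}f\|_\infty\les2^k\|f\|_{d,\Lambda}$, and in the second use $g\in L^\infty$. By Bernstein's inequality, the $j$th term of the last sum has $L^p$ norm $\les2^k\|P_jf\|_p\|\tP_jg\|_d\les2^{k-j}\|P_jf\|_p\|\nabla g\|_d$. Since $\om_k\leq\om_j$, we can sum. $\hfill\Box$

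\medskip
We now introduce the classes of data. If $\Lambda=0$, let $\varpi_k=2^{\rho k}$. If $\Lambda=1$, let $\varpi_k=2^{\rho k}\theta_k$ be any weight with $1\leq\theta_k\nearrow\infty$. Put
\[
\cC_R=\{\phi\in H^{d/2}_Q:\ \|\nabla\phi\|_{\B^\varpi_2}+\Lambda\|\phi-Q\|_2\leq R\}.
\]
For $\Lambda=0$ we always take $R$ small. For $\Lambda=1$, every compact subset of $H^{d/2}_Q$ lies in such a class, and Bernstein's inequality gives
\begin{equation}\label{nonconc}
\|\nabla\phi\|_{d,\la}\les R\inf_n(2^n\la^{-1}+\theta_n^{-1})\to0\quad\text{as }\la\to\infty,\ \text{ uniformly on }\cC_R.
\end{equation}
The following lemma uses the mollification of Schoen and Uhlenbeck \cite{SU}. For part (c), compare \cite{Ta}.

\begin{lem}\label{maps}
(a) There is $\delta_0>0$ such that $|J_\la\phi|\geq1/2$ if $\phi\in H^{d/2}_Q$ and $\|\nabla\phi\|_{d,\la}\leq\delta_0$.

(b) Let $\phi\in\cC_R$. For large $\la$, the map $\phi_\la=\Pi(J_\la\phi)$ belongs to $\cC_{CR}\cap H^\infty_Q$, and $\|\nabla\phi_\la\|_{\B^\om_2}\les\|\nabla\phi\|_{\B^\om_2}$ for every weight. Moreover $\|\phi_\la-\phi\|_2\to0$ as $\la\to\infty$.

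(c) Let $\phi,\phi'\in\cC_R\cap H^\infty_Q$ and $\ell=\|\phi-\phi'\|_2$. If $\Lambda=1$, assume that $\ell$ is small in terms of $R$ and $\varpi$. Then $\phi$ and $\phi'$ are joined by a piecewise smooth path in $\cC_{CR}\cap H^\infty_Q$ of $L^2$ length $\les(1+R)\ell$.
\end{lem}
{\bf Proof.} (a) On a ball $B$ of radius $1/\la$ we have $\|\phi(\cdot+h)-\phi\|_{L^d(B)}\leq|h|\delta_0$ for every $h$, so $\|J_\la\phi-\phi\|_{L^d(B)}\les\delta_0/\la$. Thus $J_\la\phi$ is within $O(\delta_0)$ of $\Sp$ at some point of $B$. Since $|\nabla J_\la\phi|\les\la\delta_0$, the same holds on all of $B$.

(b) This follows from (a), \eqref{nonconc} and Lemma \ref{sum}(b).

(c) Define $\la$ by $\la^{d/2}\ell=c$, where $c$ is so small that $\|J_\la(\phi-\phi')\|_\infty\leq1/4$. Part (a) applies to $\phi$ and $\phi'$ at all scales $\mu\geq\la$. Follow $J_\mu\phi$, with parameter $1/\mu$, from $\phi$ to $J_\la\phi$, then the segment to $J_\la\phi'$, then $J_\mu\phi'$ to $\phi'$. This path stays in $\{|y|\geq1/4\}$ and has length $\les R\la^{-d/2}+\ell$. Compose it with $\Pi$ and use Lemma \ref{sum}(b). $\hfill\Box$

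\medskip
Finally we recall the classical theory. For $\e=0$ see \cite{Mc,SSB}; for $\e>0$ see \cite{Me} and \cite[Chapter 15]{Tay}.

\begin{lem}\label{classical}
Let $\e\in[0,1]$ and $\phi\in H^\infty_Q$. Then \eqref{LLG} has a smooth local solution, which can be continued as long as $\|u(t)-Q\|_{H^{2d+20}}$ stays bounded. Uniqueness holds in $C([0,T];H^{2d+20}_Q)$. For $\e>0$ the solution depends smoothly on $(\e,\phi)$.
\end{lem}

The last assertion is the implicit function theorem. The leading matrix of the system has symmetric part $\e I$, so for large $n$ the linearized Cauchy problem defines an isomorphism from $L^2H^{n+1}\cap H^1H^{n-1}$ onto $L^2H^{n-1}\times H^n$. Pairing \eqref{LLG} with $\tau(u)$ gives the energy identity
\begin{equation}\label{energy}
\|\nabla u(T)\|_2^2+2\e\|\tau(u)\|_{L^2L^2}^2=\|\nabla\phi\|_2^2.
\end{equation}

\section{Uniform linear estimates}

Throughout this section $\e\in[0,1]$. We begin with the Strichartz estimate.

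\begin{lem}\label{str}
$\|w\|_{L^\infty L^2\cap L^4L^r}\les\|w(0)\|_2+\|L^0_\e w\|_{L^{4/3}L^{r'}}$.
\end{lem}
{\bf Proof.} We have $e^{tz\Delta}=e^{\e t\Delta}e^{it\Delta}$, and the first factor is a contraction on $L^r$. So the free solution obeys the usual $L^4L^r$ estimate \cite{KT}, and $\|e^{tz\Delta}\|_{L^{r'}\to L^r}\les t^{-1/2}$. The Hardy-Littlewood-Sobolev inequality then bounds the Duhamel term in $L^4L^r$. The $L^\infty L^2$ bound follows by pairing the equation with $w$. $\hfill\Box$

\medskip
The next lemma is our counterpart of \cite[Lemma 3.2]{CGH}.

\begin{lem}\label{key}
If $\beta(A)\leq1$ and $w\in\cD_k$, then
\begin{equation}\label{keyest}
\|w\|_{L^\infty L^2}^2+\pair w{L^A_0w}\les\|w(0)\|_2^2+\pair w{L^A_\e w}.
\end{equation}
\end{lem}
{\bf Proof.} The matrices $iA_j$ are Hermitian, so $\re\langle w,2iA\cdot\nabla w\rangle=-\langle w,i(\dv A)w\rangle$. Also $2\e|\langle w,A\cdot\nabla w\rangle|\leq\frac\e2\|\nabla w\|_2^2+C\|A\|_\infty^2\|w\|_2^2$. Hence
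\[
\frac d{dt}\|w\|_2^2+\e\|\nabla w\|_2^2\leq C(\|A\|_\infty^2+\|\nabla A\|_\infty)\|w\|_2^2+2\int|w||L^A_\e w|\,dx.
\]
By Gronwall's inequality, $D:=\|w\|_{L^\infty L^2}^2+\e\|\nabla w\|_{L^2L^2}^2$ is controlled by the right side of \eqref{keyest}. Now
\[
L^A_0w=L^A_\e w+\e\Delta w+2\e A\cdot\nabla w.
\]
The frequency localization gives $\|w\|_2\|\Delta w\|_2\les\|\nabla w\|_2^2+\Lambda\|w\|_2^2$, and $\Lambda T\leq1$. Therefore
\[
\pair w{\e\Delta w+2\e A\cdot\nabla w}\les\e\int_0^T\|w\|_2\big(\|\Delta w\|_2+\|A\|_\infty\|\nabla w\|_2\big)\,dt\les D,
\]
which proves \eqref{keyest}. $\hfill\Box$

\begin{lem}\label{lin}
There is $c>0$ such that the following holds. Let $\beta(A)\leq1$ and $\eta\|A\|_M\leq c$, and let $w\in\cD_k$ satisfy $\tP_kw=w$. Then
\[
[w]_k\les\|w(0)\|_2+\|L^A_\e w\|_{N_k}.
\]
\end{lem}
{\bf Proof.} We estimate the Strichartz norm by duality. For a test function $H$ let
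\[
h(s)=\int_s^Te^{(t-s)\bar z\Delta}\tP_kH(t)\,dt,\qquad h^*(t)=\overline{h(T-t)}.
\]
Then $h^*(0)=0$ and $L^0_\e h^*(t)=\overline{\tP_kH(T-t)}$. Moreover $|L^0_0h^*(t)|=|L^0_0h|(T-t)$. Applying Lemma \ref{str}, and Lemma \ref{key} with zero potential, to $h^*$, we get $[h]_k\les\|H\|_{L^{4/3}L^{r'}}$. Since
\[
\int_0^T\langle w,H\rangle\,dt=\langle w(0),h(0)\rangle+\int_0^T\langle L^0_\e w,h\rangle\,dt
\]
and $L^0_\e w=L^A_\e w+2zA\cdot\nabla w$, it follows from \eqref{basic} that
\[
\|w\|_{L^4L^r}\les\|w(0)\|_2+\|L^A_\e w\|_{N_k}+\|A\|_M[w]_k.
\]
Together with Lemma \ref{key}, this yields
\[
[w]_k^2\les\|w(0)\|_2^2+[w]_k\|L^A_\e w\|_{N_k}+\|L^A_\e w\|_{N_k}^2+c^2[w]_k^2.
\]
The lemma follows if $c$ is small. $\hfill\Box$

\section{Bilinear estimates}

Since $[\,\cdot\,]_k$ refers only to the undamped operator, the damping plays no role in the two dyadic estimates below.

\begin{lem}\label{hl} ($high\times low$)
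If $k\geq j+7$, $w\in\cD_k$ and $v\in\cD_j$, then
\[
\big\||w||v|\big\|_{L^2L^2}\les2^{(d-1)j/2-k/2}[w]_k[v]_j.
\]
\end{lem}
{\bf Proof.} Normalize $[w]_k=[v]_j=1$. Choose potentials $A,\tilde A$ with $\beta(A),\beta(\tilde A)\leq1$ such that $f=L^A_0w$ and $g=L^{\tilde A}_0v$ satisfy $\pair wf\leq2$ and $\pair vg\leq2$. The function $W(x,y,t)=w(x,t)\otimes\overline{v(y,t)}$ solves
\begin{equation}\label{W}
\partial_tW=i(\Delta_x-\Delta_y)W+b\cdot\nabla_{x,y}W+H,\qquad H=f\otimes\bar v+w\otimes\bar g.
\end{equation}
The components of $b$ are the Hermitian matrices $2iA_l(x)\otimes I$ and $I\otimes\overline{2i\tilde A_l(y)}$.

Let $\mathcal O=\{x_1>y_1\}\subset\R^{2d}$, and give its boundary $\Sigma$ the measure $dx_1dx'dy'$. The operator $Z=-i(\partial_{x_1}+\partial_{y_1})$ is tangent to $\Sigma$, hence symmetric on $L^2(\mathcal O)$. Put $\mathcal I(t)=\int_{\mathcal O}\langle W,ZW\rangle$. Then
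\[
|\mathcal I|\les2^k,\qquad \mathcal I'=2\re\int_{\mathcal O}\langle ZW,\partial_tW\rangle=:I+II+III,
\]
according to the three terms in \eqref{W}.

In $I$, the operator $i(\Delta_{x'}-\Delta_{y'})$ is skew and commutes with $Z$, so it contributes nothing. Since $i(\partial_{x_1}^2-\partial_{y_1}^2)=-(\partial_{x_1}-\partial_{y_1})Z$,
\[
I=-\int_{\mathcal O}(\partial_{x_1}-\partial_{y_1})|ZW|^2=2\int_\Sigma|ZW|^2.
\]
For $II$ we use that $b$ is Hermitian:
\begin{align*}
II&=\int_{\mathcal O}\langle b\cdot\nabla W,ZW\rangle+\langle W,Z(b\cdot\nabla W)\rangle\\
&=\int_{\mathcal O}\dv\langle W,bZW\rangle-\langle W,(\dv b)ZW\rangle+\langle W,(Zb)\cdot\nabla W\rangle.
\end{align*}
The trace inequality gives $\int_\Sigma|W|^2\les\|W\|_2\|\nabla W\|_2\les2^k$. Hence
\[
|II|\leq\int_\Sigma|ZW|^2+C2^k\big(\|b\|_\infty^2+\|\nabla b\|_\infty\big).
\]
For $III$ we have $|H||ZW|\leq(|f||v|+|w||g|)(|\nabla w||v|+|w||\nabla v|)$. Each of the four products factors into an integral in $x$ and an integral in $y$. We place the factor containing $f$ or $g$ in $L^1_t$ and the other one in $L^\infty_t$. Since $\iint|f||\nabla w|\les2^k\pair wf$ and $\iint|g||\nabla v|\les2^j\pair vg$, we get $\int_0^T|III|\,dt\les2^k$. Integrating $\mathcal I'$ in time now gives
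\[
\int_0^T\!\!\int_\Sigma|ZW|^2\les2^k.
\]

On $\Sigma$ we have $iZW=\partial_{x_1}[w(x_1,x')\otimes\bar v(x_1,y')]$, whose spectrum in $y'\in\R^{d-1}$ lies in the ball of radius $2^{j+3}$. Bernstein's inequality in $y'$, evaluated at $y'=x'$, yields
\[
\big\|\partial_1\big(w(x)\otimes\bar v(x)\big)\big\|_{L^2L^2}^2\les2^{(d-1)j+k}.
\]
The same holds for $\partial_2,\dots,\partial_d$. As $w(x)\otimes\bar v(x)$ has spectrum in $|\xi|\geq2^{k-4}$, the lemma follows. $\hfill\Box$

\begin{lem}\label{Y}
If $v\in\cD_j$, then $\|v\|_Y\les2^{j/2}2^{\rho j}\big([v]_j+\eta^{-1}\|v\|_{L^4L^r}\big)$.
\end{lem}
{\bf Proof.} We must bound $2^{k/2}\||w||v|\|_{L^2L^2}$ when $[w]_k\leq1$. For $k\geq j+7$ use Lemma \ref{hl}. Otherwise it is $\les2^{j/2}\|w\|_{L^4L^r}\|v\|_{L^4L^{2d}}\les2^{j/2}\eta^{-1}2^{\rho j}\|v\|_{L^4L^r}$. $\hfill\Box$

\medskip
We next sum the dyadic estimates for an equation with variable coefficients. Below, $V$ is a field of real linear maps of $\mathbb C^3$.

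\begin{prop}\label{mag}
There is $c_0>0$ such that the following holds. Let $\Phi\in C^1([0,T];H^\infty)$ solve $L^A_\e\Phi=V\Phi+f$, where $A=A'+A''$ is a sum of potentials. Put $q_\om=\|V\|_{L^2\B^\om_2}+\|A\|_{L^2\B^{\om^+}_2}$, and assume
\begin{equation}\label{small}
\beta(A')+\eta\|A'\|_M+\|A''\|_M+\eta^{-2}q_\rho\leq c_0.
\end{equation}
Then
\begin{align}
\|\Phi\|_{X^0}&\les\|\Phi(0)\|_2+\|f\|_{L^1L^2},\label{mag0}\\
\|\Phi\|_{X^\om}&\les\|\Phi(0)\|_{\B^\om_2}+\eta^{-1}q_\om\|\Phi\|_{L^4\B^\rho_r}\qquad\text{if }f=0.\label{mag1}
\end{align}
\end{prop}
{\bf Proof.} Let $w=P_k\Phi$, and let the subscript $<$ denote the application of $P_{\leq k-4}$. Then
\[
L_\e^{A'_<}w=2zA''_<\cdot\nabla w+P_kf+2z(I_k+II_k)+P_k(V\Phi),
\]
where
\[
I_k=[P_k,A_<]\cdot\nabla\tP_k\Phi,\qquad II_k=\sum_{l\geq k-3}P_k(P_lA\cdot\nabla P_{\leq l+6}\Phi).
\]
Lemma \ref{lin} applies to the potential $A'_<$. By \eqref{basic}, the term containing $A''_<$ has $N_k$ norm $\les c_0[w]_k$ and is absorbed. Thus
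\begin{equation}\label{dy}
[w]_k\les\|w(0)\|_2+\|P_kf\|_{L^1L^2}+\eta^{-1}\big\||I_k|+|II_k|+|P_k(V\Phi)|\big\|_{L^{4/3}L^{r'}}.
\end{equation}

We estimate the last three terms at a fixed time. The commutator estimate and \eqref{emb} give
\[
\|I_k\|_{r'}\les\|\nabla A\|_d\|\tP_k\Phi\|_r\les\|A\|_{\B^{\rho+1}_2}\|\tP_k\Phi\|_r.
\]
By Minkowski's inequality and Lemma \ref{sum}(a),
\[
\big\|\om_k\|II_k\|_{r'}\big\|_{\ell^2}\les\sum_l\om_l\|P_lA\cdot\nabla P_{\leq l+6}\Phi\|_{r'}.
\]
The sequence $2^{-l}\|\nabla P_{\leq l+6}\Phi\|_p$ has $\ell^2$ norm $\les\|\Phi\|_{\B^0_p}$. So the last sum is $\les\|A\|_{\B^{\om^+}_2}\|\Phi\|_{\B^0_{2d}}$, and for $\om\equiv1$ it is also $\les\|A\|_{\B^1_d}\|\Phi\|_{\B^0_r}$. Finally, Lemma \ref{prod}(a) and \eqref{emb} give
\[
\|V\Phi\|_{\B^\om_{r'}}\les\|V\|_{\B^\om_2}\|\Phi\|_{\B^0_{2d}}+\|V\|_{\B^0_d}\|\Phi\|_{\B^\om_r},\qquad \|V\Phi\|_{\B^0_{r'}}\les\|V\|_d\|\Phi\|_r.
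\]
We multiply \eqref{dy} by $\om_k$, take the $\ell^2$ norm, and use Minkowski's and H\"older's inequalities in time:
\[
\|\Phi\|_{X^\om}\les\|\Phi(0)\|_{\B^\om_2}+\|f\|_{L^1\B^\om_2}+\eta^{-2}q_\rho\|\Phi\|_{X^\om}+\eta^{-1}q_\om\|\Phi\|_{L^4\B^\rho_r}.
\]
The last term can be omitted if $\om\equiv1$. The third term is finite by Remark \ref{cont}, and is absorbed. $\hfill\Box$

\section{Gauge estimates}

In this section $u$ is a smooth solution of \eqref{LLG} such that, for some $E\geq1$ and all $t\in[0,T]$,
\begin{equation}\label{H}
\|\nabla u(t)\|_{d,\Lambda}\leq\delta_0,\qquad \|\nabla u(t)\|_{\B^\rho_2}+\Lambda\|u(t)-Q\|_2\leq E.
\end{equation}
The constant $\delta_0$ of Lemma \ref{maps} will be decreased once, independently of $E$. We bring the linearized equation to the form of Proposition \ref{mag}.

For $n\in\Sp$ and $X\in T_n\Sp$, let $\Omega_n(X)=nX^T-Xn^T$, and let $[n]$ be the matrix of $v\mapsto n\times v$. Along a map $n$, the connection $D_\alpha=\partial_\alpha+\Omega_n(\partial_\alpha n)$ annihilates $n$, commutes with $[n]$, and is the Levi-Civita connection on tangent fields. Its curvature is
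\begin{equation}\label{curv}
D_\alpha D_\beta-D_\beta D_\alpha=\partial_\alpha n\,\partial_\beta n^T-\partial_\beta n\,\partial_\alpha n^T=-\det(n,\partial_\alpha n,\partial_\beta n)\,[n].
\end{equation}
Along $u$, equation \eqref{LLG} reads $\partial_tu=(\e+[u])D_j\partial_ju$. Suppose that $u$ belongs to a smooth family of solutions with parameter $h$ and damping $\e(h)$. Applying $D_h$ and using $D_h\partial_\alpha u=D_\alpha\partial_hu$, we find for $v=\partial_hu$
\begin{equation}\label{linv}
D_tv=(\e+[u])\big(D_jD_jv+|\nabla u|^2v-(v\cdot\partial_ju)\partial_ju\big)+\frac{d\e}{dh}\,\tau(u).
\end{equation}
In particular $v=\partial_lu$ solves \eqref{linv} without the last term.

Let $U_\la=J_\la u$ and $n_\la=\Pi(U_\la)$ for $\la\geq\Lambda$, with $U_0=Q$. By Lemma \ref{maps}(a), $|U_\la|\geq1/2$. Define $O_\la(x,t)\in SO(3)$ by
\begin{equation}\label{ode}
\partial_\la O_\la=O_\la\,\Omega_{n_\la}(\partial_\la n_\la),\qquad O_\Lambda=g(n_\Lambda),\qquad g(n)=\exp(Qn^T-nQ^T).
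\end{equation}
Every $(x,t)$ derivative of $\partial_\la U_\la$ is $O_u(\min(\la^{\rho},\la^{-2}))$ in $L^\infty$, which is integrable in $\la$. Hence $O=\lim_{\la\to\infty}O_\la$ exists and is smooth with bounded derivatives.

For $\alpha\in\{t,1,\dots,d\}$ define $\mathcal A_\alpha(\la)$ by $O_\la D_\alpha=(\partial_\alpha+\mathcal A_\alpha)O_\la$, where $D_\alpha$ is taken along $n_\la$. That is,
\begin{equation}\label{dO}
\partial_\alpha O_\la=O_\la\Omega_{n_\la}(\partial_\alpha n_\la)-\mathcal A_\alpha(\la)O_\la.
\end{equation}
By \eqref{ode}, the corresponding coefficient in the direction $\la$ vanishes, and $\nu=O_\la n_\la$ is independent of $\la$. So \eqref{curv} gives $\partial_\la\mathcal A_\alpha=-\det(n_\la,\partial_\la n_\la,\partial_\alpha n_\la)[\nu]$. With $\Gamma_\alpha=\mathcal A_\alpha(\Lambda)$ we obtain
\begin{equation}\label{a}
\mathcal A_\alpha(\infty)=\Gamma_\alpha+a_\alpha[\nu],\qquad a_\alpha=\sum_la_{\alpha,l},\qquad a_{\alpha,l}=-\int_{2^l}^{2^{l+1}}\frac{\det(U_\la,\dot J_\la u,\partial_\alpha U_\la)}{|U_\la|^3}\,\frac{d\la}\la.
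\end{equation}
If $\Lambda=0$, then $\Gamma=0$. If $\Lambda=1$, then $\Gamma$ is the pullback by $n_1$ of the smooth form $(g\Omega-dg)g^{-1}$ on $\Sp$. This form vanishes at $Q$, because $g(Q)=I$ and $dg_Q=\Omega_Q$. Hence
\begin{equation}\label{Gam}
|\Gamma_\alpha|\les|U_1-Q|\,|\partial_\alpha U_1|,\qquad \|\nabla^n\Gamma_\alpha\|_p\les\|P_0\partial_\alpha u\|_p\quad(n\leq m+2).
\end{equation}

Finally put
\[
\Theta_\la=2^{-1/2}O_\la(I-i[n_\la]),\qquad \Theta=\Theta_\infty,\qquad \Psi_j=\Theta\,\partial_ju,\qquad A_\alpha=\Gamma_\alpha+ia_\alpha I,
\]
and $A=(A_1,\dots,A_d)$. The map $\Theta:T_u\Sp\to\mathbb C^3$ preserves the real inner product, and $\Theta[u]v=i\Theta v=[\nu]\Theta v$ for tangent $v$. Consequently $\Theta D_\alpha v=(\partial_\alpha+A_\alpha)\Theta v$. For $\Phi=\Theta v$, equation \eqref{linv} becomes
\begin{equation}\label{Phi}
L^A_\e\Phi=V\Phi+\frac{d\e}{dh}\,\Theta\tau(u),
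\end{equation}
where
\[
V\Phi=-A_t\Phi+z\big((\dv A+A_jA_j+|\Psi|^2)\Phi-\re\langle\Psi_j,\Phi\rangle\Psi_j\big).
\]
In the last formula the inner product is pointwise.

\begin{lem}\label{fixed}
At each time, for every weight $\om$ and $p\in\{2,r\}$,
\begin{gather}
\|\Psi\|_{\B^\om_p}\les_E\|\nabla u\|_{\B^\om_p}\les_E\|\Psi\|_{\B^\om_p},\label{equiv}\\
\|V\|_{\B^\om_2}+\|A\|_{\B^{\om^+}_2}\les_E\|\Psi\|_{\B^\rho_r}\|\Psi\|_{\B^\om_r}+\Lambda\|\Psi\|_{\B^\om_2}.\label{VA}
\end{gather}
\end{lem}
{\bf Proof.} (1) Proof of \eqref{equiv}. Since $|u|=1$, we have $|\nabla^nU_\la|+|\nabla^n\dot J_\la u|\les\la^n$. Recall that
\[
\mathcal A_j(\la)=\Gamma_j-\Big(\int_\Lambda^\la\det(n_\mu,\partial_\mu n_\mu,\partial_jn_\mu)\,d\mu\Big)[O_\la n_\la].
\]
The derivatives of order $n$ of $\Gamma_j$ and of the integral are $O(\la^{n+1})$. So \eqref{dO} and induction give $|\nabla^nO_\la|\les\la^n$. Thus $\la\partial_\la\Theta_\la=G_\la\dot J_\la u$ with $G_\la$ as in Lemma \ref{sum}(b), and $\Theta_\Lambda$ is a smooth function of $U_\Lambda$. That lemma gives
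\begin{equation}\label{Theta}
\|\nabla\Theta\|_{\B^\om_p}\les\|\nabla u\|_{\B^\om_p},\qquad\text{and so}\qquad\|\nabla\Theta\|_d\les E,
\end{equation}
with constants independent of $E$. Lemma \ref{prod}(b) now gives the first half of \eqref{equiv}. Applied to $\partial_ju=2(\re\Theta)^T\re\Psi_j$, where $|\Psi|=|\nabla u|$, it gives
\[
\|\nabla u\|_{\B^\om_p}\leq CE\|\Psi\|_{\B^\om_p}+C\delta_0\|\nabla u\|_{\B^\om_p}.
\]
We fix $\delta_0$ with $C\delta_0\leq1/2$, and \eqref{equiv} follows. It remains to prove \eqref{VA} with $\nabla u$ in place of $\Psi$.

(2) The spatial coefficients. Let $c_l=\sum_{j=l}^{l+2}\|P_j\nabla u\|_r$. By \eqref{a}, \eqref{cj} and Bernstein's inequality,
\begin{equation}\label{al}
\|\nabla^na_{\alpha,l}\|_p\les2^{nl}\,2^{-l}c_l\,\|P_{\leq l+2}\partial_\alpha u\|_q,\qquad \tfrac1p=\tfrac1r+\tfrac1q.
\end{equation}
We apply Lemma \ref{sum}(a) with $(p,q)=(2,2d)$ and with $(p,q)=(r',d)$:
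\[
\|a_j\|_{\B^{\om^+}_2}\les\|\nabla u\|_{\B^\rho_r}\|\nabla u\|_{\B^\om_r},\qquad \|a_j\|_{\B^\om_r}\les\|a_j\|_{\B^{\om^+}_{r'}}\les E\|\nabla u\|_{\B^\om_r}.
\]
By \eqref{Gam}, $\|\Gamma_j\|_{\B^{\om^+}_p}\les\Lambda\|\nabla u\|_{\B^\om_p}$. This bounds $A$ and $\dv A$ as required, and shows that $\|A\|_{\B^\om_r}\les_E\|\nabla u\|_{\B^\om_r}$ for every weight. The terms of $V$ which are quadratic in $A$ or in $\Psi$ are then handled by Lemma \ref{prod}(a) with $p_i=r$, $q_i=2d$.

(3) The coefficient $A_t$. We write
\begin{equation}\label{div}
\partial_tu=\dv(u\times\nabla u+\e\nabla u)+\e|\nabla u|^2u.
\end{equation}
If $\Lambda=1$, this gives $\|P_0\partial_tu\|_2\les\|\nabla u\|_2+\|\nabla u\|_2^2$, so $\|\Gamma_t\|_{\B^\om_2}\les_E\|\nabla u\|_{\B^\om_2}$.

In both regimes, Lemma \ref{prod}(b) gives $\|u\otimes\nabla u\|_{\B^\rho_p}\les_E\|\nabla u\|_{\B^\rho_p}$ for $p=2,r$. Then Lemma \ref{prod}(a) with $p_i=r$, $q_i=d$ gives $\||\nabla u|^2u\|_{\B^\rho_{r'}}\les_E\|\nabla u\|_{\B^\rho_r}$. Since $2^{-l}\|P_lf\|_{2d}\les2^{\rho l}\|P_lf\|_{r'}$, we infer from \eqref{div} and Young's inequality that
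\[
\big\|2^{-l}\|P_{\leq l+2}\partial_tu\|_{2d}\big\|_{\ell^2}\les\big\|2^{-l}\|P_l\partial_tu\|_{2d}\big\|_{\ell^2}\les_E\|\nabla u\|_{\B^\rho_r}.
\]
Now \eqref{al} with $(p,q)=(2,2d)$, the $\ell^1$ bound of Lemma \ref{sum}(a) and the Cauchy-Schwarz inequality give $\|a_t\|_{\B^\om_2}\les_E\|\nabla u\|_{\B^\rho_r}\|\nabla u\|_{\B^\om_r}$. $\hfill\Box$

\begin{lem}\label{Mest}
Let $y_j=2^{\rho j}([P_j\Psi]_j+\eta^{-1}\|P_j\Psi\|_{L^4L^r})$, summed over the components of $\Psi$. For $\alpha=1,\dots,d$,
\[
\|a_{\alpha,l}\|_M\les_E\sum_j2^{-|j-l|/2}y_j^2,\qquad \|\Gamma_\alpha\|_M\les_E\Lambda(1+\eta^{-2}T^{1/2}).
\]
\end{lem}
{\bf Proof.} By Lemma \ref{Y}, $\|P_j\Psi\|_Y\les2^{j/2}y_j$. We expand
\[
P_{\leq k}\nabla u=\sqrt2\sum_jP_{\leq k}(O^T\re P_j\Psi).
\]
A term with $j\leq k+3$ has $Y$ norm $\les2^{j/2}y_j$. If $j\geq k+4$ we may replace $O$ by $\tP_jO$. Let $K$ be the absolute value of the kernel of $P_{\leq k}$. By the Cauchy-Schwarz inequality and \eqref{Theta}, the square of this term is bounded pointwise by a constant times
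\[
(K*|\tP_jO|^2)\,(K*|P_j\Psi|^2)\les2^{2k}\|\tP_jO\|_d^2\ K*|P_j\Psi|^2\les_E2^{2(k-j)}K*|P_j\Psi|^2.
\]
Taking $M$ norms, we see that its $Y$ norm is $\les_E2^{k-j}2^{j/2}y_j$. Therefore
\[
2^{-k/2}\|P_{\leq k}\nabla u\|_Y\les_E\sum_j2^{-|j-k|/2}y_j.
\]
For $2^l\leq\la\leq2^{l+1}$, both $2^l\dot J_\la u$ and $\nabla U_\la$ are convolutions of $P_{\leq l+2}\nabla u$ with kernels bounded in $L^1$. By \eqref{a} and \eqref{basic}, $\|a_{\alpha,l}\|_M\les2^{-l}\|P_{\leq l+2}\nabla u\|_Y^2$. This gives the first bound.

Let $\Lambda=1$ and $v=U_1-Q\in\cD_0$. By \eqref{H} and \eqref{div}, $v$ and $L^0_0v$ are $O_E(1)$ in $L^\infty L^2$. Hence $[v]_0\les_E1$ and $\|v\|_{L^4L^r}\les_ET^{1/4}$. By \eqref{Gam}, $\|\Gamma_\alpha\|_M\les\|v\|_Y^2$, and Lemma \ref{Y} gives the second bound. $\hfill\Box$

\section{Proof of Theorem 1.1}

We first prove uniform estimates for smooth solutions with positive damping.

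\begin{prop}\label{apriori}
Let either $\Lambda=0$ and $R$ be small, or $\Lambda=1$ and $R,\varpi$ be arbitrary. There are $T_*>0$ and $C_*$ with the following property. For $\phi,\phi'\in\cC_R\cap H^\infty_Q$ and $\e,\e'\in(0,1]$, the corresponding smooth solutions $u,u'$ exist on $[0,T_*)$, and for $T<T_*$ and every weight $\om$,
\begin{align}
\|\nabla u\|_{L^\infty\B^\om_2\cap L^4\B^\om_r}&\leq C_*\|\nabla\phi\|_{\B^\om_2},\label{A1}\\
\|u-u'\|_{L^\infty L^2\cap L^4L^r}&\leq C_*\big(\|\phi-\phi'\|_2+\sqrt T\,|\sqrt\e-\sqrt{\e'}|\,\|\nabla\phi\|_2\big).\label{A2}
\end{align}
If $\Lambda=0$, then $T_*=\infty$ and $C_*$ depends only on $d$ and $m$.
\end{prop}
{\bf Proof.} We use a continuity argument, justified by Remark \ref{cont}. Assume on $[0,T]$ that \eqref{H} holds and that $\|\Psi\|_{X^\varpi}\leq K$. Let $\kappa$ be the $\ell^2$ norm of the sequence $2^{\rho k}\|P_k\Psi\|_{L^4L^r}$. Then $\|\Psi\|_{L^4\B^\rho_r}\leq\kappa$, and \eqref{VA} gives
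\begin{equation}\label{q}
q_\om\les_E(\eta^{-1}\kappa+\Lambda T^{1/2})\|\Psi\|_{X^\om}.
\end{equation}
Each $\Psi_j$ solves \eqref{Phi} without the last term. Suppose that \eqref{small} holds and that $\eta^{-1}\kappa+\Lambda T^{1/2}$ is small in terms of $E$. Then the last term of \eqref{mag1} is absorbed, and by \eqref{equiv},
\begin{equation}\label{Psi}
\|\Psi\|_{X^\om}\leq C_E\|\nabla\phi\|_{\B^\om_2},
\end{equation}
with $C_E$ independent of $K$ and $\eta$. We choose $K=2C_ER$, so that \eqref{Psi} improves the assumed bound on $\Psi$. It remains to verify the two smallness conditions and to improve \eqref{H}.

(1) The case $\Lambda=0$. Take $E=\eta=1$, $A'=0$ and $A''=A$. Then $\kappa\leq K$, and Lemma \ref{Mest} and \eqref{q} give $\|A\|_M+q_\rho\les K^2$. Both conditions hold if $R$ is small, for any $T$. Moreover $\|\nabla u\|_{L^\infty\B^\rho_2}\les R$ by \eqref{equiv}, which improves \eqref{H}.

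(2) The case $\Lambda=1$. By \eqref{nonconc}, a dyadic rescaling depending only on $R$ and $\varpi$ arranges that $\|\nabla\phi\|_{d,1}\leq\delta_0/2$. It changes the norms in the statement by bounded factors, uniformly in $\om$. We enlarge $R$ accordingly, with $R\geq1$, and take $E=2R$. Put
\[
A'_j=\Gamma_j+i\sum_{l<l_0}a_{j,l},\qquad A''_j=i\sum_{l\geq l_0}a_{j,l}.
\]
Let $o(1)$ denote quantities which tend to zero with $T$ when $R,\varpi,\eta,l_0$ are fixed, uniformly in $\phi$ and $\e$. Bernstein's inequality gives
\[
\kappa\les K\inf_n\big(T^{1/4}2^{n/2}+\eta^{-1}\theta_n^{-1}\big)=o(1).
\]
Hence $q_\rho=o(1)$. Also $\beta(A')\les T2^{2l_0}=o(1)$. By Lemma \ref{Mest},
\[
\|A'\|_M\les_E1+K^2+o(1),\qquad \|A''\|_M\les_EK^2\sup_j\big(\theta_j^{-2}\min(1,2^{(j-l_0)/2})\big)+o(1).
\]
We choose first $\eta$ small, then $l_0$ large, and then $T_*$ small. Both smallness conditions then hold for $T<T_*$. Finally, using \eqref{div} for frequencies below $2^n$ and \eqref{equiv} for those above,
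\[
\sup_{t\leq T}\|u(t)-\phi\|_{H^{d/2}}\les_E\inf_n\big(C_nT+K\theta_n^{-1}\big)=o(1).
\]
This improves \eqref{H} if $T_*$ is small.

In both cases \eqref{Psi} and \eqref{equiv} give \eqref{A1} as long as $u$ exists and $T<T_*$. The weights $1$ and $2^{mk}$ bound $\nabla u$ in $H^m$, and then $\|u-Q\|_2$ grows at most linearly by the equation. By Lemma \ref{classical}, $u$ exists on $[0,T_*)$.

(3) Differences. We apply the above to the class $\cC_{CR}$ of Lemma \ref{maps}. For a smooth family of solutions with data in this class, \eqref{small} holds for each member. Since $|\Theta v|=|v|$, it follows from \eqref{mag0}, \eqref{Phi} and \eqref{energy} that
\[
\|\partial_hu\|_{L^\infty L^2\cap L^4L^r}\leq C_*\Big(\|\partial_h\phi\|_2+\Big|\frac{d\e}{dh}\Big|\sqrt{T/\e}\ \|\nabla\phi\|_2\Big).
\]
Integrate first in $\e$ with $\phi$ fixed, and then along the path of Lemma \ref{maps}(c). This gives \eqref{A2}, with a larger $C_*$. If $\Lambda=1$ and $\|\phi-\phi'\|_2$ is not small, \eqref{A2} follows from \eqref{H} and $H^{d/2}\subset L^r$. $\hfill\Box$

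\medskip
{\bf Proof of Theorem \ref{main} (a), (b) and (c).} Let $\phi\in\cC_R$ and $\e\in[0,1]$. We apply Proposition \ref{apriori} in $\cC_{CR}$ to the data $\phi_\la$ of Lemma \ref{maps}(b), with dampings $\e'>0$. By \eqref{A2}, these solutions converge in $Q+C([0,T];L^2)$ as $\la\to\infty$ and $\e'\to\e$. We call the limit $S_\e(\phi)$. The limits satisfy \eqref{A1} and \eqref{A2} for all $\e,\e'\in[0,1]$, with a larger constant.

Suppose that $\phi\in H^s_Q$, $d/2\leq s\leq m$. Then \eqref{A1} and \eqref{cpt} show that the convergence holds in $C([0,T];H^s_Q)$. For the same reason $(\e,\phi)\mapsto S_\e(\phi)$ is continuous from $[0,1]\times(\cC_R\cap H^s_Q)$ to this space. Taking $s=m$ and using Lemma \ref{classical}, we see that $S_\e(\phi)$ is the smooth solution when $\phi$ is smooth, also for $\e=0$. Hence $S_\e(\phi)=\lim_\la S_\e(\phi_\la)$ is a solution for every $\phi\in\cC_R$. With $\Lambda=1$ this gives the uniform existence in (a). With $\Lambda=0$ it gives (b), using the weights $2^{(s-1)k}$.

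Let $\mathcal K\subset H^{d/2}_Q$ be compact. We claim that the above conclusions hold, with one time $T_{\mathcal K}$ and one constant, on a neighborhood $\mathcal U$ of $\mathcal K$. Otherwise, for each $n$ they would fail with time $1/n$ and constant $n$ for some data $\phi_n,\phi_n'$ within distance $1/n$ of $\mathcal K$. But $\mathcal K\cup\{\phi_n,\phi'_n:n\geq1\}$ is compact, so it lies in a single class $\cC_R$ with $\Lambda=1$. This is a contradiction.

Now let $u$ be any solution on $[0,T]$ with damping $\e$, and take $\mathcal K=u([0,T])$. Smooth solutions approximating $u$ eventually take their values in $\mathcal U$. Passing to the limit, we get
\[
u(t+t')=S_\e(u(t))(t'),\qquad 0\leq t'\leq T_{\mathcal K},\quad t+t'\leq T,
\]
and we see that $u$ extends as a solution to $[0,T+T_{\mathcal K}]$. This proves uniqueness and the persistence of $H^\sigma$ regularity, and completes (a).

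Finally let $(\e_n,\phi_n)\to(\e,u(0))$ in $[0,1]\times H^\sigma_Q$. Divide $[0,T]$ into finitely many intervals of length at most $T_{\mathcal K}$. If the solutions converge to $u$ in $H^\sigma_Q$ at the left end of one interval, their values there lie in $\mathcal U$ for large $n$. They therefore exist and converge on the whole interval. This proves the convergence in (c). Applying \eqref{A2} on each interval gives the rate $O(\sqrt\e)$. $\hfill\Box$

\medskip
{\bf Proof of Theorem \ref{main} (d).} Write $u^\e=S_\e(\phi)$. The estimates \eqref{A1} and \eqref{A2} hold for all $T$, and $e^{\e t\Delta}$ is a contraction on $L^2$ and on $\B^\om_2$. By \eqref{A1} and \eqref{cpt} it suffices to prove convergence in $L^2$. By \eqref{A2} and Lemma \ref{maps}(b) we may then assume $\phi\in H^\infty_Q$. From now on constants may depend on $\phi$.

Rotate so that $Q=(0,0,1)$. Put $f^\e=u^\e-Q$ and $\zeta^\e=u_1^\e+iu_2^\e$, and note that $u_3^\e-1=-|f^\e|^2/2$. By \eqref{A1}, and \eqref{A2} with $\phi'=Q$, the functions $f^\e$ are bounded in $L^\infty H^{m+1}\cap L^4W^{m,r}$ on $[0,\infty)$, uniformly in $\e\in[0,1]$. In particular $\partial_tf^\e$ is bounded in $L^\infty L^r$. Omitting the superscript, we have
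\[
L^0_\e\zeta=i(u_3-1)\Delta\zeta-i\zeta\Delta u_3+\e|\nabla u|^2\zeta=O\big(|f|^2|\nabla^2f|+|f||\nabla f|^2\big).
\]
Sobolev embedding and interpolation give $\|f\|_\infty^2+\|f\|_{W^{2,2d}}^2\les\|f\|_r\|f\|_{W^{m,r}}$. Let $I$ be an interval of length at least $1$, with $b=\|f\|_{L^4(I;L^r)}\leq1$. Since $\|f(t)\|_r$ is Lipschitz in $t$, it is $O(b^{4/5})$ on $I$. Consequently
\begin{equation}\label{tail}
\|L^0_\e\zeta\|_{L^{4/3}(I;L^{r'})}\les b^2,\qquad \|f\|_{L^\infty(I\times\R^d)}\les b^{2/5},\qquad b\leq\|\zeta\|_{L^4(I;L^r)}+Cb^{7/5}.
\end{equation}

Given a small $\gamma>0$, choose $t_0$ with $\|f^0\|_{L^4([t_0,\infty);L^r)}\leq\gamma$. By \eqref{tail} and Lemma \ref{str}, $e^{i(t-t_0)\Delta}\zeta^0(t_0)$ has norm at most $2\gamma$ in the same space. Put $b(t)=\|f^\e\|_{L^4([t_0,t];L^r)}$. The heat semigroup contracts $L^r$, so \eqref{A2} and Lemma \ref{str} show that, for all small $\e$,
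\[
\|e^{(t-t_0)z\Delta}\zeta^\e(t_0)\|_{L^4([t_0,\infty);L^r)}\leq3\gamma,\qquad b(t_0+1)\leq2\gamma.
\]
For $t\geq t_0+1$, Lemma \ref{str} and \eqref{tail} give $b(t)\leq3\gamma+Cb(t)^{7/5}$ as long as $b(t)\leq1$. By continuity, $b(\infty)\leq4\gamma$. Using Lemma \ref{str} and \eqref{tail} once more, we obtain
\[
\sup_{t\geq t_0}\Big(\|\zeta^\e(t)-e^{(t-t_0)z\Delta}\zeta^\e(t_0)\|_2+\|u_3^\e(t)-1\|_2\Big)\les\gamma^{2/5}
\]
for all small $\e\geq0$. Since $e^{\e t\Delta}e^{i(t-t_0)\Delta}=e^{(t-t_0)z\Delta}e^{\e t_0\Delta}$, it follows that
\[
\sup_{t\geq0}\|u^\e(t)-e^{\e t\Delta}u^0(t)\|_2\leq C\gamma^{2/5}+\sup_{t\leq t_0}\|u^\e(t)-e^{\e t\Delta}u^0(t)\|_2.
\]
The last term is $O(\sqrt{\e t_0})$ by \eqref{A2} and \eqref{energy}. Letting $\e\to0$ and then $\gamma\to0$ proves (d). $\hfill\Box$

\begin{thebibliography}{99}
\small

\bibitem{AS} F. Alouges and A. Soyeur, On global weak solutions for Landau-Lifshitz equations: existence and nonuniqueness, Nonlinear Anal., 18 (1992) 1071-1084.

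\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, Fourier Analysis and Nonlinear Partial Differential Equations, Springer, 2011.

\bibitem{Be} I. Bejenaru, Global results for Schr\"odinger maps in dimensions $n\geq3$, Comm. Partial Differential Equations, 33 (2008) 451-477.

\bibitem{BIKT} I. Bejenaru, A.D. Ionescu, C.E. Kenig and D. Tataru, Global Schr\"odinger maps in dimensions $d\geq2$: small data in the critical Sobolev spaces, Ann. of Math., 173 (2011) 1443-1506.

\bibitem{CSU} N.-H. Chang, J. Shatah and K. Uhlenbeck, Schr\"odinger maps, Comm. Pure Appl. Math., 53 (2000) 590-602.

\bibitem{CGH} M. Chen, B. Guo and L. Han, Uniform local well-posedness and inviscid limit for the Benjamin-Ono-Burgers equation, arXiv:1903.03291.

\bibitem{CH} P.-H. Chung and D. Han, Continuation and threshold global strong solutions for the two-dimensional Landau-Lifshitz-Gilbert equation, arXiv:2610.02714.

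\bibitem{DW} W. Ding and Y. Wang, Local Schr\"odinger flow into K\"ahler manifolds, Sci. China Ser. A, 44 (2001) 1446-1464.

\bibitem{Do} B. Dodson, Bilinear Strichartz estimates for the Schr\"odinger map problem, arXiv:1210.5255.

\bibitem{DS} B. Dodson and P. Smith, A controlling norm for energy-critical Schr\"odinger maps, Trans. Amer. Math. Soc., 367 (2015) 7193-7220.

\bibitem{Gi} T.L. Gilbert, A phenomenological theory of damping in ferromagnetic materials, IEEE Trans. Magn., 40 (2004) 3443-3449.

\bibitem{GHo} B. Guo and M. Hong, The Landau-Lifshitz equation of the ferromagnetic spin chain and harmonic maps, Calc. Var. Partial Differential Equations, 1 (1993) 311-334.

\bibitem{GH} Z. Guo and C. Huang, The inviscid limit for the Landau-Lifshitz-Gilbert equation in the critical Besov space, Sci. China Math., 60 (2017) 2155-2172; arXiv:1508.07118.

\bibitem{GW} Z. Guo and B. Wang, Global well-posedness and inviscid limit for the Korteweg-de Vries-Burgers equation, J. Differential Equations, 246 (2009) 3864-3901.

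\bibitem{GL} S. Guti\'errez and A. de Laire, The Cauchy problem for the Landau-Lifshitz-Gilbert equation in BMO and self-similar solutions, Nonlinearity, 32 (2019) 2522-2563.

\bibitem{IT} M. Ifrim and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, Forum Math. Pi, 11 (2023) e31.

\bibitem{IK} A.D. Ionescu and C.E. Kenig, Low-regularity Schr\"odinger maps, II: global well-posedness in dimensions $d\geq3$, Comm. Math. Phys., 271 (2007) 523-559.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math., 120 (1998) 955-980.

\bibitem{LL} L. Landau and E. Lifshitz, On the theory of the dispersion of magnetic permeability in ferromagnetic bodies, Phys. Z. Sowjetunion, 8 (1935) 153-169.

\bibitem{LLW} J. Lin, B. Lai and C. Wang, Global well-posedness of the Landau-Lifshitz-Gilbert equation for initial data in Morrey spaces, Calc. Var. Partial Differential Equations, 54 (2015) 665-692.

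\bibitem{Mc} H. McGahagan, An approximation scheme for Schr\"odinger maps, Comm. Partial Differential Equations, 32 (2007) 375-400.

\bibitem{Me} C. Melcher, Global solvability of the Cauchy problem for the Landau-Lifshitz-Gilbert equation in higher dimensions, Indiana Univ. Math. J., 61 (2012) 1175-1200.

\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er., 42 (2009) 261-290.

\bibitem{SU} R. Schoen and K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, J. Differential Geom., 18 (1983) 253-268.

\bibitem{Sm} P. Smith, Conditional global regularity of Schr\"odinger maps: subthreshold dispersed energy, Anal. PDE, 6 (2013) 601-686.

\bibitem{SSB} P.-L. Sulem, C. Sulem and C. Bardos, On the continuous limit for a system of classical spins, Comm. Math. Phys., 107 (1986) 431-454.

\bibitem{T1} T. Tao, Global regularity of wave maps II. Small energy in two dimensions, Comm. Math. Phys., 224 (2001) 443-544.

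\bibitem{T2} T. Tao, Geometric renormalization of large energy wave maps, Journ\'ees \'Equations aux D\'eriv\'ees Partielles, (2004) Exp. XI.

\bibitem{Ta} D. Tataru, Rough solutions for the wave maps equation, Amer. J. Math., 127 (2005) 293-377.

\bibitem{Tay} M.E. Taylor, Partial Differential Equations III: Nonlinear Equations, 2nd ed., Springer, 2011.

\end{thebibliography}
\end{document}
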